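\documentclass[a4paper]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\D}{\pmb D}
\newcommand{\oS}{\overline S}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title{Nef b-divisors and Monge--Amp\`ere fibrations}
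\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C17; Secondary 32U05, 32W20, 14H60, 14G40.}
\keywords{b-divisors, Chern--Weil theory, Hilbert--Samuel formula, Jacobi forms, moduli of vector bundles, canonical heights.}

\begin{document}

\begin{abstract}
We extend the Chern--Weil and Hilbert--Samuel theory of the line bundle of Jacobi forms to every polarized family of compact complex manifolds, over a quasi-projective base, whose curvature form solves the homogeneous Monge--Amp\`ere equation. Nothing is assumed at infinity. We prove that such a family is algebraic and that its metric defines a nef b-divisor. The degree of this b-divisor on any subvariety is a curvature integral, and a Hilbert--Samuel formula holds. The key step is a logarithmic bound for the Sobolev constant and the entropy of the fibres. As an application, we obtain these formulae, and a canonical height, for the Quillen metric on moduli spaces of stable bundles of coprime rank and degree over a varying curve.
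\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Mumford \cite{Mum} proved that Chern--Weil theory holds for the invariant metrics of automorphic bundles on toroidal compactifications of locally symmetric varieties. Burgos Gil, Kramer and K\"uhn \cite{BKK} found that this fails for the line bundle of Jacobi forms on the universal elliptic curve. They repaired it by replacing divisors with b-divisors, that is, with compatible families of divisors on all birational models. Botero and Burgos Gil \cite{BB} then built an intersection theory of nef toroidal b-divisors and proved a Hilbert--Samuel formula for the big ones. Their goal was an intersection theory for naturally occurring singular metrics in which both formulae hold. Dang and Favre \cite{DF} defined intersection products of arbitrary nef b-divisors, and Siegel--Jacobi forms were treated in \cite{BBHJ}.

Positivity alone does not give either formula. The Chern--Weil formula fails for some semipositive metrics \cite{BBJ,DX}, and the Hilbert--Samuel formula fails for some big and nef b-divisors \cite[Appendix]{BBHJ}. The real problem is thus to control a given metric at infinity. In \cite{BKK,BBHJ} this is done with explicit formulae for degenerating period matrices. In \cite{GV,YZ} it is done by Tate's limit argument, which needs a group law or a polarized endomorphism. The general results of \cite{Guo,Don} take such control as a hypothesis.

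We show here that the required control follows from a differential equation. The curvature $\omega$ of the line bundle of Jacobi forms of weight zero satisfies $\omega^{n+1}=0$, where $n$ is the dimension of the fibres, and this is all that we shall use. Let $S$ be a smooth connected complex quasi-projective variety of dimension $d$. A \emph{polarized Monge--Amp\`ere fibration} over $S$ is a proper holomorphic submersion $\pi\colon X\to S$, with connected fibres $X_t$ of dimension $n\ge1$, together with a holomorphic line bundle $L$ and a smooth hermitian metric $h$ whose curvature $\omega=c_1(L,h)$ satisfies
\[
 \omega|_{X_t}>0\quad\text{for all }t\in S,\qquad \omega^{n+1}=0.
\]
The terminology follows Wan and Wang \cite{WW}. We write $V=\int_{X_t}\omega^n$. Examples include polarized abelian schemes with their Betti forms, hence all Kuga fibre varieties, and flag bundles of unitary local systems. We shall see that moduli spaces of stable bundles on a varying curve are examples too. The manifold $X$ is not assumed to be algebraic.

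Fix a smooth projective compactification $\oS$ with simple normal crossings boundary $B$. Let $\tau\ge1$ be a Green function for $B$, so that $\tau$ is locally $-\log|z_1\cdots z_a|^2+O(1)$. A \emph{model metric} is one that extends smoothly to a $\Q$-line bundle on some compactification. A metric is \emph{moderate} if it differs from a model metric by a factor $e^{O(\tau)}$.

\begin{theointro}\label{thmA}
Let $(X,L,h)$ be a polarized Monge--Amp\`ere fibration over $S$. Then $X$ and $L$ have unique algebraic structures for which $\pi$ is a projective morphism and $h$ is moderate.
\end{theointro}

Our main estimate says that $h$ is uniformly close to model metrics.

\begin{theointro}\label{thmB}
There are a K\"ahler form $\beta$ on a compactification of $X$, a constant $C$ and model metrics $h_m$ on $L$, for $m\ge1$, such that
\[
 |\log(h/h_m)|\le C\,m^{-1/(n+2)}\,\tau,\qquad c_1(L,h_m)\ge-\beta/m .
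\]
\end{theointro}

To speak of weights, let $\Lambda$ be an algebraic line bundle on $S$ with a smooth metric of semipositive curvature $\lambda$. Assume that a power of $\Lambda$ has an extension to $\oS$ on which the metric differs from a smooth one by a factor bounded above and below by constant multiples of powers of $\tau$. Semipositive automorphic line bundles and Hodge line bundles of families of curves are of this kind \cite{Mum}. The space $J_{k,m}$ of \emph{Jacobi forms of weight $k$ and index $m$} consists of the holomorphic sections $s$ of $L^m\otimes\pi^*\Lambda^k$ such that $|s|^2=O(e^{\epsilon\tau})$ for every $\epsilon>0$.

\begin{theointro}\label{thmC}
The metric $h$ and a non-zero rational section of $L$ determine a nef Weil b-divisor $\D$. For every closed irreducible subvariety $Z\subseteq X$ of dimension $e$,
\[
 \int_Z\omega^e=\D^e\cdot Z<\infty .
\]
Moreover, for all integers $k,m\ge1$,
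\[
 \lim_{\ell\to\infty}\frac{\dim J_{\ell k,\ell m}}{\ell^{n+d}}
 =\frac{m^nV}{n!}\cdot\frac{k^d}{d!}\int_S\lambda^d .
\]
\end{theointro}

In the language of \cite{YZ}, the b-divisor $\D$ gives a nef adelic line bundle on $X$ over $\C$. For abelian schemes, the algebraicity in Theorem~\ref{thmA} is due to Borel \cite{Bor}, and Theorem~\ref{thmC} can be obtained from \cite{BBHJ,GV,YZ}. The following non-abelian case seems to be out of reach of those methods.

\begin{theointro}\label{thmD}
Let $\mathcal C\to S$ be a smooth projective family of curves of genus $g\ge2$, let $r\ge2$, and let $\xi$ be a line bundle on $\mathcal C$ of relative degree prime to $r$. Let $X\to S$ be the moduli space of stable bundles of rank $r$ and determinant $\xi$, and let $(L,h)$ be the determinant line bundle \eqref{eq:det} with its Quillen metric. Then $(X,L,h)$ is a polarized Monge--Amp\`ere fibration, and the algebraic structures of Theorem~\ref{thmA} are the usual ones. In particular, Theorems~\ref{thmB} and~\ref{thmC} hold for the Quillen metric.
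\end{theointro}

When $S$ is a curve we obtain a canonical height on any polarized Monge--Amp\`ere fibration, in particular on these moduli spaces. We also determine the subvarieties that have Zariski dense small points (Corollary~\ref{cor:height}). We do not prove that $\D$ is toroidal, and we treat neither singular fibres nor number fields.

The proofs use the foliation $\ker\omega$. Along each leaf the complex structure of the fibres gives a holomorphic map to the Siegel upper half space. The resulting negativity of curvature goes back to Burns \cite{Bur} and was developed in \cite{WW,Ber}. We use it to show that the Sobolev constant and the entropy of $X_t$ are both $O(\tau(t))$. The entropy bound shows that a section with bounded $L^2$ norm can only be large on a set of small measure. The Sobolev bound then turns this into a pointwise estimate.

Two earlier ideas guided this argument. Chi Li \cite{CLi} used entropy to prove that geodesic rays of finite Mabuchi slope are maximal, which is an integrated form of Theorem~\ref{thmB} for rays. Yang Li \cite{YLi} used Bergman kernel estimates at the scale $|\log|t||$ for one-parameter degenerations of Calabi--Yau metrics. The metrics $h_m$ are given by Demailly's construction \cite{Dem92}.

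Section~\ref{sec:log} collects facts about logarithmic growth, and Section~\ref{sec:MA} contains the estimates that come from the foliation. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:alg} and~\ref{sec:approx}. In Section~\ref{sec:bdiv} we pass from metrics to b-divisors and deduce Theorem~\ref{thmC}. Section~\ref{sec:app} gives the applications, including Theorem~\ref{thmD}.

\section{Logarithmic growth}\label{sec:log}

In this section we fix notation and give a criterion for a function on $S$ to be $O(\tau)$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A metric is identified with its squared norm, so that $c_1(L,he^{-u})=c_1(L,h)+dd^cu$. The letter $C$ denotes positive constants that do not depend on the point of $S$ or $X$. Objects on $S$ are pulled back without change of notation. For standard facts on plurisubharmonic (psh) functions we refer to \cite{Dem}.

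\subsection{Functions on the base}

Let $\alpha$ be a K\"ahler form on $\oS$. For each component $B_i$ of $B$ put $\tau_i=-\log|\sigma_i|^2$, where $\sigma_i$ is the canonical section of $\OO(B_i)$ with a smooth metric. We scale these metrics so that $\tau_i\ge1$ and
\[
 \alpha_P=\alpha-\sum_i dd^c\log\tau_i
\]
is a K\"ahler form of Poincar\'e type on $S$. We take $\tau=1+\sum\tau_i$. Then $\pm dd^c\tau\le C\alpha$ on $S$.

Fix a finite atlas of $\oS$ and a small $c>0$. For $t\in S$ let $U_t\subseteq S$ be a coordinate ball with centre $t$ and radius $ce^{-\tau(t)}$, and let $\av_t$ denote the average over $U_t$. We have $\tau=\tau(t)+O(1)$ on $U_t$, and the volume of $U_t$ is at least $e^{-C\tau(t)}$.

\begin{Def}
We denote by $\QQ$ the convex cone of smooth functions $u\colon S\to\R$ such that $dd^c(u+w)\ge-C\alpha$ for some $C$ and some smooth function $w=O(\tau)$.
\end{Def}

This cone is stable under adding smooth functions that are $O(\tau)$. It contains every smooth $u$ with $dd^cu\ge-C\alpha_P$.

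\begin{lemma}\label{lem:Q}
Let $u\in\QQ$.
\begin{enumerate}
\item If $\int_Se^u\alpha^d<\infty$, then $u\le C\tau$.
\item If there is $v\in\QQ$ with $v\le C\tau$ and $u+v\le C\tau$, then $u\le C\tau$.
\item If $-u\in\QQ$ and $u\le C\tau$, then $u=O(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean value inequality gives $u(t)\le\av_tu+C\tau(t)$. Since $\av_tu\le\log\av_te^u$, we get (1).

For (2), choose $w=O(\tau)$ such that $v+w\le0$ and $dd^c(v+w)\ge-C\alpha$. Then $v+w$ extends to a quasi-psh function on $\oS$. By Skoda's theorem, $e^{-\epsilon(v+w)}$ is integrable for some $\epsilon>0$. Jensen's inequality gives $-\av_tv\le C\tau(t)$, hence $\av_tu\le C\tau(t)$.

Statement (3) follows from (2) applied to the pair $(-u,u)$.
\end{proof}

\subsection{Model metrics}\label{sec:models}

Let $\pi\colon X\to S$ be a smooth projective morphism of relative dimension $n$. A \emph{model} of $X$ is a smooth projective variety $\oX$ with a morphism to $\oS$ whose restriction over $S$ is $\pi$.

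\begin{Def}
A metric on an algebraic line bundle $M$ on $X$ is a \emph{model metric} if a positive power of $M$ extends to a smooth hermitian line bundle on a model. A metric $h$ is \emph{moderate} if $\log(h/h_0)=O(\tau)$ for a model metric $h_0$.
\end{Def}

On a common model, two extensions of $M$ differ by a $\Q$-divisor lying over $B$. Hence any two model metrics differ by a factor $e^{O(\tau)}$. The Fubini--Study metric defined by finitely many generating algebraic sections is a model metric, as one sees by resolving the base locus at infinity. For a moderate metric, a holomorphic section $s$ is algebraic if and only if $\log|s|\le C\tau$, by Riemann's extension theorem and GAGA.

\begin{lemma}\label{lem:Deligne}
Let $\theta_0,\dots,\theta_n$ be curvature forms of model metrics. Then $\pi_*(\theta_0\wedge\dots\wedge\theta_n)=\gamma+dd^cw$, where $\gamma$ is a smooth form on $\oS$ and $w=O(\tau)$ is smooth on $S$.
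\end{lemma}

\begin{proof}
By flattening, there are a modification $\oS'\to\oS$, which is an isomorphism over $S$, and a flat projective extension of $\pi$ over $\oS'$ to which powers of the given hermitian line bundles extend smoothly. The metric on their Deligne pairing is continuous on $\oS'$ \cite{Mor}. Over $S$ it is smooth, and its curvature is a positive multiple of the fibre integral \cite{Del}. The restriction of the pairing to $S$ also extends to $\oS$. Comparing with a smooth metric on such an extension gives the result.
\end{proof}

\section{Monge--Amp\`ere fibrations}\label{sec:MA}

From now on $(X,L,h)$ is a polarized Monge--Amp\`ere fibration over $S$, and $\mu_t=V^{-1}\omega^n|_{X_t}$. The goal of this section is a maximum principle on $X_t$ with a constant of order $\tau(t)$.

\subsection{The leaves}

Decompose $\omega$ along the vertical tangent bundle and its $\omega$-orthogonal complement. The equation $\omega^{n+1}=0$ says that the second summand vanishes. Thus $\omega\ge0$, and $\ker\omega$ is a complex distribution complementary to the fibres. It is integrable because $d\omega=0$. Its \emph{leaves} are complex manifolds which are covering spaces of $S$, and transport along them preserves $\omega$.

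Over a simply connected open set $U\ni t_0$ we therefore have a diffeomorphism $\Phi\colon U\times X_{t_0}\to\pi^{-1}(U)$. It is holomorphic in the first variable and identifies $\mu_t$ with $\mu_{t_0}$. For a $(1,1)$-form $\gamma$ on $X$,
\begin{equation}\label{eq:leafavg}
 V^{-1}\pi_*(\gamma\wedge\omega^n)=\int_{X_{t_0}}\Phi(\cdot,x)^*\gamma\;d\mu_{t_0}(x).
\end{equation}
Let $\eta$ be the curvature of the metric on $K_{X/S}$ induced by the volume forms $\mu_t$. The first part of the next lemma is a form of the estimates in \cite{Bur,Ber}.

\begin{lemma}\label{lem:Schwarz}\leavevmode
\begin{enumerate}
\item On every leaf, $0\le\eta\le C\alpha_P$.
\item Fix $t_0\in S$. For every $t\in S$ there is a symplectomorphism $X_{t_0}\to X_t$ under which the Riemannian metric tensors satisfy
\[
 (C\tau(t))^{-1}g_{t_0}\le g_t\le C\tau(t)\,g_{t_0}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Pull the fibration back by a holomorphic map from the unit disc, with coordinate $w$. Fix a point $x$ of the central fibre and linear Darboux coordinates $(p,q)$ on its tangent space at $x$. Transport gives compatible complex structures on this vector space, depending on $w$. The $(1,0)$-forms of each of them have a unique basis $\zeta=dp+Z(w)\,dq$, where $Z$ is symmetric and $Y=\operatorname{Im}Z>0$.

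If $z_1,\dots,z_n$ are local holomorphic fibre coordinates, the same space is spanned by the covectors $d_x(z_i\circ\Phi(w,\cdot))$, which are holomorphic in $w$. So $Z$ is holomorphic, and $\zeta_1\wedge\dots\wedge\zeta_n$ is a holomorphic frame of $K_{X/S}$ along the leaf. The metric is $g_w(v,v)=\overline{\zeta(v)}{}^{\,T}Y^{-1}\zeta(v)$. Hence the squared norm of this frame is a constant times $\det Y$.

Since $Y$ is harmonic and positive definite, Harnack's inequality gives
\begin{equation}\label{eq:Harnack}
 \frac{1-|w|}{1+|w|}\,Y(0)\le Y(w)\le\frac{1+|w|}{1-|w|}\,Y(0).
\end{equation}
Moreover $-\partial_w\partial_{\bar w}\log\det Y=\|Y^{-1/2}(\partial_wY)Y^{-1/2}\|^2$, with the Hilbert--Schmidt norm. By \eqref{eq:Harnack}, its value at $w=0$ is bounded in terms of $n$. There is $c>0$ such that every tangent vector of $S$ of $\alpha_P$-length $c$ is the derivative at $0$ of a holomorphic disc in $S$. This proves (1).

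Any non-zero vector $v$ is $\partial/\partial p_1$ in suitable Darboux coordinates, and then $g_w(v,v)=(Y^{-1})_{11}$. So, by \eqref{eq:Harnack}, transport over a hyperbolic distance $\varrho$ in a disc changes the metric tensor by a factor at most $e^\varrho$.

Now let $t$ be a point of a boundary chart $(\Delta^*)^a\times\Delta^{d-a}$ with all $|t_i|\le1/2$. Let $t'$ be obtained by moving the first $a$ coordinates radially to modulus $1/2$. The universal cover of the chart is a polydisc. In it there is a holomorphic disc through lifts of $t$ and $t'$, on which their distance satisfies
\[
 e^\varrho=\max_{i\le a}\frac{|\log|t_i||}{\log2}\le C\tau(t).
\]
Using finitely many charts, we are reduced to points in a compact subset of $S$, for which (2) is clear.
\end{proof}

\subsection{A maximum principle on the fibres}

Put $\kappa=(n+1)/n$ and $\delta=1-1/\kappa=1/(n+1)$. For a Lipschitz function $u$ on $X_t$ let $\mathcal D_t(u)=V^{-1}\int_{X_t}du\wedge d^cu\wedge\omega^{n-1}$. The Sobolev--Poincar\'e inequality on $X_{t_0}$ and Lemma~\ref{lem:Schwarz}(2) give
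\begin{equation}\label{eq:Sobolev}
 \Big\|u-\int u\,d\mu_t\Big\|^2_{L^{2\kappa}(\mu_t)}\le C\tau(t)\,\mathcal D_t(u).
\end{equation}
We apply the truncation method of De Giorgi and Stampacchia.

\begin{prop}\label{prop:max}
Let $\psi\colon X_t\to[-\infty,\infty)$ be continuous. Assume that, where it is finite, $\psi$ is smooth and $\omega+dd^c\psi\ge0$. If $c\in\R$ and $\mu_t\{\psi>c\}\le1/2$, then
\[
 \sup_{X_t}\psi\le c+C\tau(t)\,\mu_t\{\psi>c\}^{\delta},
\]
with $C$ independent of $t$, $\psi$ and $c$.
\end{prop}

\begin{proof}
For $y\ge c$ put $u_y=\max(\psi-y,0)$, $F(y)=\int u_y\,d\mu_t$ and $p(y)=\mu_t\{\psi>y\}$. Integration by parts gives $\mathcal D_t(u_y)\le F(y)$. By H\"older's inequality,
\[
 F(y)\le\|u_y\|_{2\kappa}\,p(y)^{1-1/(2\kappa)}\le2^{-1/2}\|u_y\|_{2\kappa}.
\]
Therefore \eqref{eq:Sobolev} gives $\|u_y\|_{2\kappa}^2\le KF(y)$ with $K=C\tau(t)$. It follows that $F\le Kp^{1+\delta}$.

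The function $F$ is Lipschitz and $F'=-p$ almost everywhere. On the interval $(c,\sup\psi)$ it is positive, so
\[
 -\big(F^{\delta/(1+\delta)}\big)'\ge\tfrac{\delta}{1+\delta}\,K^{-1/(1+\delta)} .
\]
Integrating, we find $\sup\psi-c\le\frac{1+\delta}{\delta}K^{1/(1+\delta)}F(c)^{\delta/(1+\delta)}\le\frac{1+\delta}{\delta}Kp(c)^\delta$.
\end{proof}

\section{Algebraicity}\label{sec:alg}

In this section we prove Theorem~\ref{thmA}. We embed $X$ by square integrable sections, show that the image is algebraic, and then bound the metric.

\subsection{An embedding}

The polarized manifolds $(X_t,L|_{X_t})$ have the same Hilbert polynomial. By Matsusaka's big theorem there is $k\ge1$ such that $K_{X_t}\otimes L^j$ is very ample for all $t$ and all $j\ge k$. In this section $j\in\{k,k+1\}$.

Choose a hermitian line bundle $A$ on $\oS$ which is so positive that the following holds. For each $t\in S$ there is a function $\psi_t\le0$, smooth on $\oS\setminus\{t\}$ and equal to $d\log|z-z(t)|^2$ near $t$, such that $c_1(A)+dd^c\psi_t\ge\alpha$. Put
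\[
 N_j=K_X\otimes L^j\otimes A=K_{X/S}\otimes L^j\otimes K_{\oS}\otimes A,
\]
with the metric induced by $\mu_t$, $h$, $\alpha^d$ and the metric of $A$. By Lemma~\ref{lem:Schwarz}(1), its curvature on each leaf is at most $C\alpha_P$.

\begin{lemma}\label{lem:sections}
There is a finite dimensional space $W_j$ of holomorphic sections $u$ of $N_j$, satisfying $\int_S\big(\int|u|^2d\mu_t\big)\alpha^d<\infty$, which surjects onto $H^0(X_t,N_j)$ for every $t$.
\end{lemma}

\begin{proof}
Up to a constant, the integral is the $L^2$ norm of $u$ as a top degree form with values in $L^j\otimes A$. By Kodaira vanishing, $\pi_*N_j$ is locally free with fibres $H^0(X_t,N_j)$. So a section on $X_t$ extends to a section $u_0$ over a neighbourhood of $t$. Let $\chi$ be a cut-off function on that neighbourhood, equal to $1$ near $t$.

The manifold $X\setminus X_t$ has a complete K\"ahler metric, obtained by adding $\omega$ to one on $S\setminus\{t\}$. With the weight $e^{-\psi_t}$, the curvature of $L^j\otimes A$ is at least $\omega+\alpha>0$. By the $L^2$ estimates on such manifolds \cite[Chapter~VIII, \S6]{Dem}, we can solve $\bar\partial v=\bar\partial(\chi u_0)$ with $|v|^2e^{-\psi_t}$ integrable. Then $v$ extends holomorphically across $X_t$. It vanishes there because $e^{-\psi_t}$ is not integrable. So $\chi u_0-v$ is a global $L^2$ extension of the given section.

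For a finite dimensional space of $L^2$ sections, the set of $t$ where surjectivity fails is analytic. Choose a point in each of its countably many irreducible components. By Baire's theorem in the Hilbert space of $L^2$ sections, one tuple of sections restricts to a basis over all these points. Adding this tuple lowers the dimension of the bad set, and we conclude by induction.
\end{proof}

We obtain a closed holomorphic embedding
\[
 \iota\colon X\longrightarrow S\times\PP(W_k^*)\times\PP(W_{k+1}^*).
\]
Let $\rho_j>0$ be the sum of the squared pointwise norms of a basis of $W_j$, and put $b_j(t)=\int\log\rho_j\,d\mu_t$. On each leaf, $dd^c\log\rho_j\ge-C\alpha_P$. Averages of psh functions are psh, and so are logarithms of averages of their exponentials. Since $\mu_t$ is invariant under transport, both $b_j$ and $\log\int\rho_j\,d\mu_t$ belong to $\QQ$. Jensen's inequality and Lemma~\ref{lem:Q}(1) give
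\begin{equation}\label{eq:b}
 b_j\in\QQ,\qquad b_j\le\log\int\rho_j\,d\mu_t\le C\tau .
\end{equation}

\begin{prop}
The image of $\iota$ is Zariski closed.
\end{prop}

\begin{proof}
Let $a$ be the degree of the fibres in the Segre embedding, and let $\mathcal P$ be the space of forms of bidegree $(a,a)$. Each $\iota(X_t)$ is the common zero set of the elements of $\mathcal P$ that vanish on it. View $P\in\mathcal P$ as a section of $(N_k\otimes N_{k+1})^a$, and define on $S\times\mathcal P$
\[
 \Psi(t,P)=\log\int_{X_t}|P|^{1/a}\,d\mu_t .
\]
The argument used for \eqref{eq:b}, with $P$ as an additional variable, gives $dd^c\Psi\ge-C\alpha_P$. Since $|P|^{1/a}\le C\|P\|^{1/a}(\rho_k+\rho_{k+1})$, we also have $\Psi\le C\tau+\frac1a\log\|P\|$. Hence $\Psi-C\sum\log\tau_i-C\tau$ extends to a quasi-psh function on $\oS\times\mathcal P$.

Let $\Sigma=\{(t,P):P|_{X_t}=0\}$. The function $\Psi$ is finite outside $\Sigma$. Near a point $y_0\in\Sigma$ it satisfies $\Psi(y)\le\frac1a\log|y-y_0|+O(1)$. So $\Sigma$ is the part over $S$ of the set where the extension has Lelong number at least $1/a$. That set is analytic in $\oS\times\mathcal P$ by Siu's theorem \cite{Siu}. It is invariant under scaling of $P$, so it is algebraic by Chow's theorem.

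The complement of $\iota(X)$ is a projection of $\{(t,x,P):(t,P)\in\Sigma,\ P(x)\ne0\}$. Thus $\iota(X)$ is constructible. Being closed in the Euclidean topology, it is Zariski closed.
\end{proof}

We give $X$ the algebraic structure of $\iota(X)$. We give $N_k$ and $N_{k+1}$ those of $\OO(1,0)$ and $\OO(0,1)$, and $L=N_{k+1}\otimes N_k^{-1}$ the induced one.

\subsection{The growth of the metric}

Since $L$ is relatively ample, there are $m_1\ge1$ and a line bundle $A_1$ on $\oS$ such that algebraic sections of $L^{m_1}\otimes A_1$ embed $X$ in some $S\times\PP^R$. A smooth metric on $A_1$ then gives a model metric $h_0$ on $L$ whose curvature $\theta$ satisfies $m_1\theta=\omega_{FS}-c_1(A_1)$. In particular $\theta$ is positive on the fibres and $\theta\ge-C\alpha$. Write
\[
 h=h_0e^{-\varphi},\qquad\omega=\theta+dd^c\varphi .
\]

\begin{prop}\label{prop:phi}
We have $\varphi=O(\tau)$.
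\end{prop}

\begin{proof}
We first bound the functions
\[
 a_i(t)=V^{-1}\int_{X_t}\varphi\,\omega^i\wedge\theta^{n-i}\quad(0\le i\le n),\qquad
 E=\frac1{n+1}\sum_{i=0}^na_i,\qquad I=E-a_n .
\]
Integration by parts gives $a_0\ge\dots\ge a_n$ and $a_{n-1}-a_n=\mathcal D_t(\varphi)$. Therefore
\begin{equation}\label{eq:ai}
 0\le a_i-a_n\le(n+1)I .
\end{equation}
Since $\omega^{n+1}=0$, we have
\[
 dd^cE=-\frac{\pi_*\theta^{n+1}}{(n+1)V},\qquad
 dd^ca_n=-V^{-1}\pi_*(\theta\wedge\omega^n)\le C\alpha .
\]
So $-a_n\in\QQ$, and $\pm E\in\QQ$ by Lemma~\ref{lem:Deligne}. The Fubini--Study metrics of $N_k$ and $N_{k+1}$ induce the model metric $h\rho_k/\rho_{k+1}$ on $L$. Thus $\varphi=\log\rho_k-\log\rho_{k+1}+O(\tau)$, and
\[
 a_n+b_{k+1}=b_k+O(\tau)\in\QQ .
\]

It follows that $I$ and $v=b_{k+1}-I=(a_n+b_{k+1})-E$ belong to $\QQ$. By \eqref{eq:b} and \eqref{eq:ai}, both $v$ and $I+v$ are at most $C\tau$. Lemma~\ref{lem:Q}(2) gives $I\le C\tau$. Next, $E+b_{k+1}=I+b_k+O(\tau)\le C\tau$. So $E\le C\tau$ by Lemma~\ref{lem:Q}(2), and $E=O(\tau)$ by Lemma~\ref{lem:Q}(3). With \eqref{eq:ai} we conclude that $a_i=O(\tau)$ for all $i$.

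We now bound $\varphi$ from below. By \eqref{eq:Sobolev},
\[
 \|\varphi-a_n\|^2_{L^2(\mu_t)}\le C\tau\,(a_{n-1}-a_n)\le C\tau^2 .
\]
Hence $\mu_t\{-\varphi>C\tau\}\le1/2$ for $C$ large. Since $\omega+dd^c(-\varphi)=\theta\ge0$ on $X_t$, Proposition~\ref{prop:max} gives $\varphi\ge-C_1\tau$ for some constant $C_1$.

Finally let $x\in X_t$. After a unitary transformation of $\PP^R$, take standard affine coordinates $z$ centred at $x$. The function $m_1(\varphi+C_1\tau(t))+\log(1+|z|^2)$ is non-negative and psh on $X_t\cap\{|z|<1\}$. By the mean value inequality on complex submanifolds of the unit ball, its value at $x$ is at most a dimensional constant times its integral. That integral is at most $C(a_0+C\tau)$. Thus $\varphi\le C\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Existence has just been shown. For any structure as in the statement and any line bundle $A'$ on $\oS$, the algebraic sections of $L^m\otimes A'$ are the holomorphic sections with $\log|s|\le C\tau$. Given two such structures, choose $m$ and $A'$ so that $L^m\otimes A'$ and $L^{m+1}\otimes A'$ are very ample for both. These bundles have the same algebraic sections for the two structures, so the structures agree.
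\end{proof}

\section{Approximation by model metrics}\label{sec:approx}

In this section we prove Theorem~\ref{thmB}. Let $\oX$ be a model obtained by resolving the closure of $X$ in $\oS\times\PP^R$, using blow-ups with centres over $B$. Subtracting an exceptional divisor from a large multiple of the pull-back of an ample class, we get an ample line bundle $G$ on $\oX$ with
\begin{equation}\label{eq:G}
 G|_X\simeq L^{m_0}\otimes A_0
\end{equation}
for some $m_0\ge1$ and some line bundle $A_0$ on $\oS$. Fix a metric $h_G$ on $G$ with positive curvature $\beta$.

After replacing $G$ by a power, the following holds with a fixed constant $C$.
\begin{itemize}
\item[(OT)] Let $F$ be a line bundle on $\oX$ with a psh metric, and $x$ a point where the weight is finite. Then $F\otimes G$ has a section $s$ with $|s(x)|=1$ and $\int|s|^2\beta^{n+d}\le C$.
\end{itemize}
This is the usual consequence of the Ohsawa--Takegoshi theorem. One extends from $x$ to a coordinate ball, cuts off, and solves a $\bar\partial$-equation with a weight equal to $(n+d)\log|z-x|^2$ near $x$.

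\subsection{The entropy of the fibres}

Define volume forms $\nu_t$ on $X_t$ by $\beta^{n+d}=\nu_t\wedge\alpha^d$. Put $f=\mu_t/\nu_t$, a positive smooth function on $X$.

\begin{prop}\label{prop:entropy}
We have $\int\log^+f\,d\mu_t\le C\tau(t)$.
\end{prop}

\begin{proof}
On $\oX$, the function $\beta^n\wedge\alpha^d/\beta^{n+d}$ is locally comparable to the sum of the squared moduli of the maximal minors of $d\pi$. Their common zeros lie over $B$. By the Nullstellensatz, $\nu_t\le e^{C\tau}\beta^n|_{X_t}$. Hence $\nu_t(X_t)\le e^{C_2\tau}$ for some $C_2>0$. By Jensen's inequality, the entropy $H(t)=\int\log f\,d\mu_t$ satisfies $H\ge-C_2\tau$.

The forms $\nu_t$ define a model metric on $K_{X/S}$. Its curvature $\eta_0$ is smooth on $\oX$, and $dd^c\log f=\eta-\eta_0$. Put
\[
 H_1(t)=V^{-1}\sum_{i=0}^{n-1}\int_{X_t}\varphi\,\eta_0\wedge\omega^i\wedge\theta^{n-1-i}.
\]
We have $\pm\eta_0\le C\beta$, and $\int_{X_t}\beta\wedge\omega^i\wedge\theta^{n-1-i}$ does not depend on $t$. So $H_1=O(\tau)$ by Proposition~\ref{prop:phi}. Moreover
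\[
 V\,dd^c(H+H_1)=\pi_*(\eta\wedge\omega^n)-\pi_*(\eta_0\wedge\theta^n).
\]
The first term lies between $0$ and $C\alpha_P$, by \eqref{eq:leafavg} and Lemma~\ref{lem:Schwarz}(1). Lemma~\ref{lem:Deligne} applies to the second. Thus $\pm H\in\QQ$, and Lemma~\ref{lem:Q}(3), applied to $-H$, gives $H=O(\tau)$.

Finally, $f_1=e^{C_2\tau}f\ge f$ is the density of $\mu_t$ with respect to a measure of mass at most one. Since $y\log y\ge-1$, we get $\int\log^+f_1\,d\mu_t\le H+C_2\tau+1$.
\end{proof}

We deduce a Bernstein--Markov inequality which is uniform in the family.

\begin{prop}\label{prop:BM}
There is $C$ such that, for all $t\in S$, $m\ge1$ and $s\in H^0(X_t,L^m)$,
\[
 \sup_{X_t}|s|^2\le\exp\big(Cm^{\frac{n+1}{n+2}}\tau(t)\big)\int_{X_t}|s|^2\,d\nu_t .
\]
\end{prop}

\begin{proof}
Assume that the integral equals $1$, and let $T\ge1$. By Proposition~\ref{prop:entropy} and Markov's inequality,
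\[
 \mu_t\{|s|^2>e^{2T\tau}\}\le\mu_t\{f>e^{T\tau}\}+e^{T\tau}\nu_t\{|s|^2>e^{2T\tau}\}
 \le\frac CT+e^{-T\tau}\le\frac{C_3}T,
\]
with $C_3\ge1$. If $T\ge2C_3$, Proposition~\ref{prop:max} applies to $\psi=\frac1m\log|s|^2$ and $c=2T\tau/m$. It gives
\[
 \sup\psi\le\big(2T/m+CT^{-1/(n+1)}\big)\tau .
\]
Take $T=2C_3m^{(n+1)/(n+2)}$.
\end{proof}

\subsection{Bergman metrics}

\begin{proof}[Proof of Theorem~\ref{thmB}]
In this proof the constants do not depend on $m$. Extend $L$ to a line bundle on $\oX$ and twist it by a large multiple of $B$. Since $h$ is moderate, we obtain an extension $F$ on which the local weights of $h$ are bounded above. They are psh on $X$, so $h$ extends to a psh metric on $F$.

Let $\mathcal H_m$ be the finite dimensional Hilbert space of sections of $F^m\otimes G$ with $\int|s|^2\beta^{n+d}<\infty$. For $x\in X$, let $K_m(x)$ be the supremum of $|s(x)|^2$ over its unit ball. This is also the sum of $|s_i(x)|^2$ over an orthonormal basis. By (OT), $K_m\ge1/C$ on $X$.

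For an upper bound, take $s$ in the unit ball. By \eqref{eq:G} it is a section of $L^{m+m_0}\otimes A_0$. Denote by $\|s\|$ its pointwise norm for $h$ and a fixed smooth metric on $A_0$. Since $h$ is moderate, $\|s\|$ and $|s|$ differ by a factor $e^{O(\tau)}$ that depends neither on $s$ nor on $m$.

Let $x\in X_t$, and follow the leaf through $x$ over the ball $U_t$. The form $\omega$ vanishes on this leaf, so $dd^c\log\|s\|^2\ge-C\alpha$ on it, unless $s$ vanishes there identically. The mean value inequality and Proposition~\ref{prop:BM} give
\[
 \|s(x)\|^2\le C\av_t\Big(t'\mapsto\sup_{X_{t'}}\|s\|^2\Big)
 \le\exp\big(Cm^{\frac{n+1}{n+2}}\tau(t)\big)\int_{\pi^{-1}(U_t)}|s|^2\beta^{n+d}.
\]
We have shown that
\[
 -C\le\log K_m\le Cm^{\frac{n+1}{n+2}}\tau .
\]

Now $h^mh_G/K_m$ is the Fubini--Study metric defined by algebraic sections that generate $L^m\otimes G$ on $X$. Hence $h_m=hK_m^{-1/m}$ is a model metric with $m\,c_1(L,h_m)+\beta\ge0$. It satisfies the required estimate.
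\end{proof}

\section{Chern--Weil and Hilbert--Samuel formulae}\label{sec:bdiv}

In this section we attach a nef b-divisor to any semipositive metric that can be approximated as in Theorem~\ref{thmB}, and we compute its degrees and its volume. This step is close to \cite{GV,YZ,Guo} and to \cite[Section~5]{BB}. We include proofs for completeness.

\subsection{The b-divisor of an adelic metric}

\begin{Def}
A smooth metric $h_M$ with semipositive curvature on an algebraic line bundle $M$ on $X$ is \emph{adelic} if, for every rational $\epsilon>0$, there is a model metric $h_\epsilon$ with
\[
 |\log(h_M/h_\epsilon)|\le\epsilon\tau+O(1),\qquad c_1(M,h_\epsilon)\ge-\epsilon\beta .
\]
The bounded term may depend on $\epsilon$.
\end{Def}

Tensor products of adelic metrics are adelic. From now on we write $G$ additively, and we replace it by a multiple so that $G\pm B$ are ample on $\oX$.

Fix a non-zero rational section $\sigma$ of $M$. Its divisor on the extension given by $h_\epsilon$ is a Cartier b-divisor $\D_\epsilon$ with rational coefficients. Comparing the metrics gives $\pm(\D_\epsilon-\D_{\epsilon'})\le(\epsilon+\epsilon')B$. Hence the $\D_\epsilon$ converge coefficientwise to a Weil b-divisor $\D$, independent of the choice of the $h_\epsilon$, with
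\begin{equation}\label{eq:sandwich}
 \D_\epsilon-\epsilon B\le\D\le\D_\epsilon+\epsilon B .
\end{equation}
The Cartier classes $P_\epsilon=\D_\epsilon+2\epsilon G$ are nef and converge to the class of $\D$. So $\D$ is nef in the sense of \cite{DF}. In the pseudo-effective order,
\[
 \D\le P_\epsilon\le\D+3\epsilon G .
\]

The same construction applies on a resolution of the closure of any irreducible subvariety $Z\subseteq X$ of dimension $e$. Given $e$ adelic metrics, we write $\D_1\cdots\D_e\cdot Z$ for the product, in the sense of \cite{DF}, of the resulting nef classes. This product is multilinear and monotone for the pseudo-effective order, and it extends the product of Cartier classes. Therefore
\begin{equation}\label{eq:limit}
 \D_1\cdots\D_e\cdot Z=\lim_{\epsilon\to0}P_{1,\epsilon}\cdots P_{e,\epsilon}\cdot\overline Z .
\end{equation}

\subsection{Degrees and volumes}

\begin{lemma}\label{lem:Stokes}
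Let $Z\subseteq X$ be a closed analytic subset of pure dimension $e\ge1$, and let $\epsilon>0$. For $1\le i\le e$, let $\gamma_i$ and $\gamma_i'=\gamma_i+dd^cu_i$ be smooth closed semipositive $(1,1)$-forms on $X$, with $|u_i|\le\epsilon\tau+O(1)$. Assume that $\mathcal N=\int_Z\bigwedge_i(\gamma_i+\alpha)$ is finite. Then
\begin{gather*}
 \int_Z\bigwedge_i(\gamma_i'+\alpha)\le(1+C\epsilon)^e\mathcal N,\\
 \Big|\int_Z\bigwedge_i\gamma_i'-\int_Z\bigwedge_i\gamma_i\Big|\le eC\epsilon(1+C\epsilon)^e\mathcal N,
\end{gather*}
where $C$ depends only on $\tau$ and $\alpha$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $\gamma'=\gamma+dd^cu$ be as in the statement, and let $\Theta$ be a product of $e-1$ closed semipositive $(1,1)$-forms with $\int_Z\alpha\wedge\Theta<\infty$. We claim that
\begin{equation}\label{eq:onestep}
 \int_Z\gamma'\wedge\Theta\le\int_Z\gamma\wedge\Theta+C\epsilon\int_Z\alpha\wedge\Theta .
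\end{equation}
Both inequalities follow from this by replacing one factor at a time, in either direction.

Let $\chi$ be a smooth non-increasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta$ be a smooth function with bounded derivative which vanishes on $[3,\infty)$ and satisfies $\vartheta''\ge|\chi''|$. For $T\ge1$, the functions $\chi_T=\chi(\tau/T)$ and $\vartheta_T=\vartheta(\tau/T)$ have compact support in $X$, and
\[
 \pm dd^c\chi_T\le dd^c\vartheta_T+(C/T)\alpha .
\]
Applying Stokes' theorem twice, we get
\[
 \int_Z\chi_T(\gamma'-\gamma)\wedge\Theta=\int_Zu\,dd^c\chi_T\wedge\Theta
 \le\big(2\epsilon T+O(1)\big)\frac CT\int_Z\alpha\wedge\Theta .
\]
Letting $T\to\infty$ proves \eqref{eq:onestep}.
\end{proof}

\begin{theorem}\label{thm:CWHS}\leavevmode
\begin{enumerate}
\item Consider $e$ adelic metrics, with curvatures $\omega_i$ and b-divisors $\D_i$. For every closed irreducible subvariety $Z\subseteq X$ of dimension $e$,
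\[
 \int_Z\omega_1\wedge\dots\wedge\omega_e=\D_1\cdots\D_e\cdot Z .
\]
\item Let $(M,h_M)$ be adelic, with b-divisor $\D$. Then $H^0(\ell\D)$ is the space of holomorphic sections $s$ of $M^\ell$ with $|s|^2=O(e^{\epsilon\tau})$ for all $\epsilon>0$, and
\[
 \lim_{\ell\to\infty}\frac{h^0(\ell\D)}{\ell^{n+d}/(n+d)!}=\D^{n+d}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), use Lemma~\ref{lem:Stokes} with $\gamma_i=\omega_i+2\epsilon\beta$ and $\gamma_i'=c_1(h_{i,\epsilon})+2\epsilon\beta$. The forms $\gamma'_i$ are smooth on a model. Taking $\epsilon=1$ and exchanging the roles of $\gamma_i$ and $\gamma'_i$, we see that $\int_Z\bigwedge(\omega_i+2\beta+\alpha)$ is finite. So $\mathcal N$ stays bounded as $\epsilon\to0$. Since $\int_Z\bigwedge\gamma_i'=P_{1,\epsilon}\cdots P_{e,\epsilon}\cdot\overline Z$, the claim follows from the lemma and \eqref{eq:limit}.

In (2) we identify $s$ with the function $s/\sigma^\ell$. For rational $c$, a holomorphic section satisfies $|s|^2_{h_\epsilon}=O(e^{c\tau})$ if and only if it belongs to $H^0(\ell\D_\epsilon+cB)$. Together with \eqref{eq:sandwich}, this gives the description of $H^0(\ell\D)$. We also have
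\[
 H^0\big(\ell(\D_\epsilon-\epsilon B)\big)\subseteq H^0(\ell\D)\subseteq H^0\big(\ell(\D_\epsilon+\epsilon B)\big).
\]
The volume of $\D_\epsilon+\epsilon B$ is at most $P_\epsilon^{n+d}$. On the other side, $\D_\epsilon-\epsilon B=P_\epsilon-\epsilon(2G+B)$ is a difference of nef classes. By Siu's inequality \cite[\S2.2]{Laz}, its volume is at least
\[
 P_\epsilon^{n+d}-(n+d)\,\epsilon\,P_\epsilon^{n+d-1}\cdot(2G+B).
\]
Volumes of $\Q$-divisors on smooth projective varieties are limits, and both bounds tend to $\D^{n+d}$ as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The metric $h$ is adelic by Theorem~\ref{thmB}, and Theorem~\ref{thm:CWHS}(1) gives the first formula.

The metric of $\Lambda$ extends to a psh metric with zero Lelong numbers on a $\Q$-line bundle on $\oS$. This bundle is nef \cite{Dem92}, so it has smooth metrics with curvature at least $-\epsilon\alpha$ for every $\epsilon>0$. Thus $\pi^*\Lambda$ is adelic, and so is $L^m\otimes\pi^*\Lambda^k$. Since $\omega^{n+1}=0$ and $\lambda^{d+1}=0$,
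\[
 \int_X(m\omega+k\lambda)^{n+d}=\binom{n+d}{n}m^nk^d\,V\int_S\lambda^d .
\]
The second formula now follows from the two parts of Theorem~\ref{thm:CWHS}.
\end{proof}

\section{Applications}\label{sec:app}

We first give two consequences for subvarieties of an arbitrary polarized Monge--Amp\`ere fibration. Then we turn to moduli of vector bundles.

\subsection{Subvarieties and canonical heights}

\begin{cor}
A closed analytic subset $Z\subseteq X$ of pure dimension $e\ge1$ is algebraic if and only if $\int_Z(\omega+\alpha)^e<\infty$. In particular, it is algebraic if it is a union of leaves.
\end{cor}

\begin{proof}
For $c$ large, $\theta+c\alpha$ is the restriction of a K\"ahler form on $\oS\times\PP^R$. By Proposition~\ref{prop:phi} and Lemma~\ref{lem:Stokes}, the condition is equivalent to $Z$ having finite volume for this form. By the theorems of Bishop and Chow, this is equivalent to algebraicity. For a union of leaves, the integral equals $\binom ed\int_{Z\cap X_t}\omega^{e-d}\int_S\alpha^d$.
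\end{proof}

Assume in the rest of this subsection that $S$ is a curve. Closed points of the generic fibre correspond to closed irreducible curves $\Gamma\subseteq X$ that dominate $S$. We define their \emph{canonical height} by
\[
 \widehat h(\Gamma)=\frac1{\deg(\Gamma/S)}\int_\Gamma\omega=\frac{\D\cdot\Gamma}{\deg(\Gamma/S)} .
\]
By \eqref{eq:sandwich}, it differs by at most $\epsilon\deg B$ from the height defined by $\D_\epsilon$. So it is a Weil height for $L$. It is non-negative, and it vanishes exactly when $\Gamma$ is a leaf. For abelian schemes, the direct implication below is a main step in the proof of the geometric Bogomolov conjecture in \cite{CGHX}.

\begin{cor}\label{cor:height}
Let $Z\subseteq X$ be a closed irreducible subvariety dominating $S$. The points of height at most $c$ are Zariski dense in $Z$ for every $c>0$ if and only if $Z$ is a union of leaves.
\end{cor}

\begin{proof}
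Put $\dim Z=e+1$ and $v=\int_Z\omega^{e+1}$. We have $v=0$ if and only if $\ker\omega$ is tangent to $Z$ at every regular point. By analytic continuation along the leaves and continuity of transport, this means that $Z$ is a union of leaves. We may assume $e\ge1$.

We work on a resolution of the closure of $Z$ on which $\D_\epsilon$ is determined. Let $F$ be the class of a fibre over $\oS$. As $\epsilon\to0$, we have $P_\epsilon^{e+1}\to v$, while $P_\epsilon^e\cdot F$ tends to the $L$-degree of the generic fibre of $Z$, which is positive.

Suppose that $v>0$. For small $\epsilon,c>0$, the class $\D_\epsilon-\epsilon B-cF=P_\epsilon-(2\epsilon G+\epsilon B+cF)$ is big by Siu's inequality. By \eqref{eq:sandwich}, $\widehat h\ge c$ outside a proper closed subset of $Z$.

Suppose that $v=0$. Choose an ample rational class $P'$ close to $P_\epsilon$. General complete intersections of $e$ divisors in a multiple of $P'$ give a Zariski dense set of points of height at most $(P_\epsilon\cdot P'^e)/(F\cdot P'^e)$. This can be made arbitrarily small.
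\end{proof}

\subsection{Moduli of vector bundles}

We now use the notation of Theorem~\ref{thmD}. The morphism $X\to S$ is smooth and projective, with connected fibres of dimension $n=(r^2-1)(g-1)$. Let $q\colon\mathcal C\times_SX\to X$ be the projection. Universal bundles exist locally on $X$, and their endomorphism bundles glue to a bundle $\mathcal A$.

By the theorem of Narasimhan and Seshadri \cite{NS}, the projectivization of a stable bundle comes from an irreducible representation of the fundamental group in $PU(r)$. The form $\tr(ab^*)$ then defines a smooth metric on $\mathcal A$, which is flat on the fibres of $q$. We put
\begin{equation}\label{eq:det}
 L=(\det Rq_*\mathcal A)^{-1}\otimes(\det Rq_*\OO)^{r^2},
\end{equation}
and we let $h$ be the Quillen metric, formed with the hyperbolic metrics of the curves. The restriction of $L$ to $X_t$ is $K_{X_t}^{-1}$.

\begin{proof}[Proof of Theorem~\ref{thmD}]
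We start with the Monge--Amp\`ere equation. Let $\Omega$ be the curvature of $\mathcal A$. Since $\tr\Omega=0$, the curvature formula of \cite{BGS} gives $\omega=-q_*\mathrm{ch}_2(\mathcal A)$, a constant multiple of $q_*\tr(\Omega\wedge\Omega)$. On $X_t$ this is a positive multiple of the Narasimhan--Atiyah--Bott K\"ahler form \cite{ZT}.

Let $u,v$ be tangent vectors to $X$ at a point $[E]\in X_t$, with lifts $\tilde u,\tilde v$ along the fibre $\mathcal C_t$ of $q$. As $\Omega$ vanishes on this fibre, $\omega(u,v)$ is a constant multiple of
\begin{equation}\label{eq:AB}
 \int_{\mathcal C_t}\tr(\iota_{\tilde u}\Omega\wedge\iota_{\tilde v}\Omega).
\end{equation}
Over a small ball $U\ni t$ we have $\pi_1(\mathcal C_U)=\pi_1(\mathcal C_t)$. So the representation attached to $E$ defines a flat projective bundle on $\mathcal C_U$. Since $H^2(\mathcal C_U,\OO^*)=0$, it is the projectivization of a vector bundle. After twisting by a line bundle, we may assume that this bundle restricts to $E$ and has determinant $\xi$. It is stable on each fibre, so it defines a holomorphic section $U\to X$ through $[E]$.

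The pull-back of $\mathcal A$ by this section is flat on $\mathcal C_U$. Hence \eqref{eq:AB} vanishes whenever $u$ is tangent to the section. It follows that $\omega$ has rank $n$, and $\omega^{n+1}=0$. The leaves are the unitary isomonodromic deformations.

Let $(X',L')$ be the algebraic structure given by Theorem~\ref{thmA}. The fibres are Fano manifolds with finite automorphism groups \cite{NR}. So $\mathrm{Isom}_S(X,X')$ is separated, of finite type and quasi-finite over $S$. The identity map is a holomorphic section of it. Its image is a closed irreducible analytic subset of maximal dimension, hence an irreducible component, hence algebraic. Therefore $X=X'$.

The bundle $L'\otimes L^{-1}$ is trivial on the fibres. So it comes from an algebraic line bundle on $S$, and the identity map is a holomorphic trivialization of the latter. We must show that this trivialization is algebraic. It suffices to find a smooth variety $S'$, dominant and generically finite over $S$, an $S$-morphism $\sigma\colon S'\to X$, and an algebraic section of constant non-zero norm of a positive power of $\sigma^*L$. Indeed, such a section is also algebraic for $L'$, because $h$ is moderate on $L'$. A power of the trivialization is then algebraic over $S'$. So its graph is an irreducible component of an algebraic set, and it is algebraic.

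Consider the bundles $E$ for which there are $r^2$ line bundles $N$ with $E\otimes N\simeq E$. Such $N$ are $r$-torsion, so these bundles form a Zariski closed subset of $X$. This subset meets every fibre. To see it, send one pair of standard generators of the fundamental group to clock and shift matrices whose commutator is the primitive $r$-th root of unity prescribed by $\deg\xi$, and send the other generators to the identity.

For such an $E$, the bundle $\End E$ is the orthogonal sum of the $r^2$ bundles $N$. By uniqueness of the unitary structure, each of them consists of scalar multiples of unitary maps. We can therefore choose $\sigma\colon S'\to X$ so that $\sigma^*\mathcal A=\bigoplus N_i$, algebraically and orthogonally. The determinant gives isomorphisms $N_i^r\simeq\OO$, which are isometries up to a constant.

Write $\Delta(N)=\det Rq_*N\otimes(\det Rq_*\OO)^{-1}$. By \cite{Del} there are algebraic isomorphisms
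\[
 \Delta(N\otimes N')\simeq\Delta(N)\otimes\Delta(N')\otimes\langle N,N'\rangle,
\]
which are isometries for the Quillen and Deligne metrics. They give
\[
 \OO\simeq\Delta(N_i)^r\otimes\langle N_i,N_i\rangle^{r(r-1)/2},\qquad \OO\simeq\langle N_i,N_i\rangle^r,
\]
isometrically up to constants. So $\Delta(N_i)^{2r}$ has an algebraic section of constant non-zero norm. Since $\sigma^*L=\bigotimes\Delta(N_i)^{-1}$, the same is true of $\sigma^*L^{2r}$.
\end{proof}

\begin{exa}
Take $r=2$ and $d=3g-3$, with $S$ generically finite over the moduli space of curves, and let $\Lambda$ be the Hodge line bundle. The degree $V$ is known \cite{Tha}. For the resulting non-abelian Jacobi forms, Theorem~\ref{thmC} gives
\[
 \dim J_{\ell k,\ell m}\sim
 \frac{2^{5g-5}(2^{2g-2}-2)\,|\mathsf B_{2g-2}|}{(2g-2)!\,(3g-3)!}\,
 (km\ell^2)^{3g-3}\int_S\lambda^{3g-3},
\]
where $\mathsf B_{2g-2}$ is the Bernoulli number.
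\end{exa}

\end{document}
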